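# De-Biasing the Lasso at Nearly Linear Sparsity for General Designs and Most Signs

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the design covariance is unknown, inference at the $n^{-1/2}$ rate about a coordinate of an $s_0$-sparse regression vector requires $s_0\lesssim\sqrt n/\log p$ in the minimax sense. This paper shows that the restriction is caused by an exponentially small set of sign patterns. Fix any deterministic design with bounded sparse eigenvalues, any support and any magnitudes of the coefficients. Outside a fraction $e^{-t}$ of the sign vectors, the remainder of the de-biased Lasso is smaller than its classical bound by a factor $\sqrt{s_0/t}$, up to a loss of $p^{o(1)}$. For sub-Gaussian designs of polynomial dimension, the usual intervals are therefore valid for most signs up to $s_0=n^{1-o(1)}$. No knowledge of the covariance, sparsity of its inverse, incoherence or minimum signal strength is needed.

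A convex modification of the penalty removes the $p^{o(1)}$ loss and is minimax optimal. If a fraction $e^{-t}$ of the signs may be discarded, the minimax rate for $s_0\le p^{0.49}$ is
$$\frac1{\sqrt n}+\frac{\sqrt{s_0\min(s_0,t)}\,\log p}{n}.$$
Hence the sharp sample size requirement for most signs is $n\gg s_0(\log p)^2$, against $n\gg s_0^2(\log p)^2$ for all signs.

## 1. Introduction

We observe
$$y=X\beta+\varepsilon,\tag{1.1}$$
where $X\in\mathbb R^{n\times p}$, the noise $\varepsilon\sim N(0,\sigma^2I_n)$ is independent of $X$, and $\beta$ has at most $s_0$ nonzero entries. We ask how large $n$ must be for inference at the $n^{-1/2}$ rate about
$$\theta=\langle a_0,\beta\rangle,\qquad \|a_0\|_2=1,$$
when the mechanism that produced $X$ is unknown.

The method of [25, 19, 10] corrects an initial estimator $\hat\beta$ with a score vector $z=z(X)$:
$$\hat\theta=\langle a_0,\hat\beta\rangle+\langle z,y-X\hat\beta\rangle/n.\tag{1.2}$$
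Its error is
$$\hat\theta-\theta=\langle z,\varepsilon\rangle/n+\langle w,\hat\beta-\beta\rangle,\qquad w=a_0-X^\top z/n.\tag{1.3}$$
The first term is normal given $X$. For sub-Gaussian designs one can arrange $\|w\|_\infty\lesssim\sqrt{(\log p)/n}$, and Hölder's inequality bounds the second term by a multiple of $\sigma s_0(\log p)/n$. This leads to the requirement $n\gg(s_0\log p)^2$, although $n\gg s_0\log p$ suffices to estimate $\beta$. Cai and Guo [6] proved that the quadratic requirement cannot be removed, uniformly in $\beta$, when the design covariance $\Sigma$ is unknown and $s_0\le p^{0.49}$. See [23] for general $a_0$, and [15] for the failure of the $n^{-1/2}$ rate with dense $\beta$.

Results that pass the threshold $s_0\approx\sqrt n$ have relied on further structure. For Gaussian designs with known $\Sigma$, Javanmard and Montanari [11] reached $n\gg s_0(\log p)^2$ under an $\ell_1$ condition on $\Sigma^{-1}$. Bellec and Zhang [1] reached $n\gg s_0\log(p/s_0)$ without that condition, by means of a degrees-of-freedom adjustment; see [2, 8] for $p\asymp n$. For unknown $\Sigma$, the results of [1, 11, 4] transfer the square-root sparsity requirement from $\beta$ to $\Sigma^{-1}a_0$. Other results assume that most coefficients are large [13], or that the design behaves like a rotationally invariant one [14]. For general designs the theory remains below $\sqrt n$; see [21] for a recent account.

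We show that no such structure is needed for most $\beta$. The design, the direction $a_0$, the support and the magnitudes $|\beta_j|$ may all be chosen jointly by an adversary. Only a small set of sign vectors is excluded. The resulting requirements compare as follows.

| Design | Coefficient vectors | Sample size |
|---|---|---|
| Gaussian, known $\Sigma$ [1] | all | $n\gg s_0\log(p/s_0)$ |
| sub-Gaussian, unknown $\Sigma$ [10, 6] | all | $n\gg s_0^2(\log p)^2$, sharp |
| sub-Gaussian, unknown $\Sigma$ (Theorem 2.1) | all magnitudes, most signs | $n\gg s_0(\log p)^2$, sharp |

The last line follows from a theorem for deterministic designs. It says that the error of the Lasso behaves like a centered sub-Gaussian vector when the signs are uniform.

The use of random signs to pass a square-root threshold goes back to Tropp [18] and Candès and Plan [7], who studied recovery and prediction with incoherent designs and random supports. Random column signs also drive the universality theory of [9] for $p\asymp n$.

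In our setting the cancellation in $\langle w,\hat\beta-\beta\rangle$ would follow from Hoeffding's inequality if the design were orthogonal or the Lasso sign consistent. In general the error is a nonlinear function of all the signs, and the bounded differences inequality gives no gain over Hölder's. A Lipschitz bound is not enough either: on $\{-1,1\}^{s_0}$, the Euclidean distance to $\{\xi:\sum_j\xi_j\le0\}$ has variance of order $\sqrt{s_0}$. Our main tool, Proposition 5.2, controls the responses of the Lasso to all single sign changes jointly.

Section 2 defines the estimators and states the result for unknown $\Sigma$. Section 3 gives the finite-sample results for deterministic designs, and Section 4 the minimax rate. Section 5 derives the upper bounds from Lemma 5.1 and Proposition 5.2. These two results and the lower bound are proved in Appendices A–D.

## Notation

Throughout, $p\ge3$, $1\le s_0\le p$, $S=\operatorname{supp}(\beta)$, $G=X^\top X/n$ and $\|v\|_G=\|Xv\|_2/\sqrt n$. The restriction $v_U$ is identified with its extension by zero, and $\|w\|_{(k)}=\max_{|U|\le k}\|w_U\|_2$. For a matrix $M$, $\|M\|$ is the operator norm, and $\operatorname{row}(M)$ and $\operatorname{col}(M)$ are the largest Euclidean norms of a row and of a column.

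Let $\pi$ be the uniform probability on $\{-1,1\}^p$ and $\beta^\xi=(\xi_j\beta_j)_{j\le p}$. Under $\mathbb P_\xi$, model (1.1) holds with coefficient vector $\beta^\xi$, and $\theta=\langle a_0,\beta^\xi\rangle$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on the conditioning parameter $\kappa$ below.

## 2. De-biasing for most signs

### 2.1. The estimators

The initial estimator is
$$\hat\beta\in\operatorname*{arg\,min}_{b}\Big\{\frac{\|y-Xb\|_2^2}{2n}+\lambda^2\sum_{j=1}^p\rho(b_j/\lambda)\Big\},\qquad\lambda=A\sigma\sqrt{\frac{\log p}n},\tag{2.1}$$
with a constant $A\ge8$. The choice $\rho(b)=|b|$ gives the Lasso. We also consider the *rounded Lasso*,
$$\rho(b)=\int_0^{|b|}\big\{2-(1-\sqrt x)_+^2\big\}\,dx.\tag{2.2}$$
This penalty is convex and lies between $|b|$ and $2|b|$. Its thresholding function $\eta=(\mathrm{id}+\partial\rho)^{-1}$ is odd and equals $0$ on $[0,1]$, $(x-1)^2/4$ on $[1,3]$, and $x-2$ on $[3,\infty)$. It produces exact zeros, and $\eta'$ is $\frac12$-Lipschitz.

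The two cases are treated together through the factor
$$K_p=\begin{cases}C(\kappa)&\text{for the rounded Lasso},\\ \exp\{C(\kappa,A)(\log\log p)^2\}=p^{o(1)}&\text{for the Lasso},\end{cases}\tag{2.3}$$
with sufficiently large constants.

Unless stated otherwise, the score vector is that of [10],
$$z=\operatorname*{arg\,min}\big\{\|z\|_2:\ \|X^\top z/n-a_0\|_\infty\le\mu\big\},\tag{2.4}$$
with $z=0$ if the constraint is infeasible. Put $V=\|z\|_2^2/n$ and $Z_n=\langle z,\varepsilon\rangle/(\sigma\sqrt n)$, so that $Z_n\sim N(0,V)$ given $X$.

### 2.2. Unknown $\Sigma$

Suppose that the rows of $X$ are independent copies of a centered vector $x$ with covariance $\Sigma$, and that for a constant $\kappa>4$,
$$(2/\kappa)I_p\preceq\Sigma\preceq I_p/2,\qquad\mathbb Ee^{\langle v,x\rangle}\le e^{\kappa\|v\|_2^2}\quad\text{for all }v.\tag{2.5}$$
The bound $1/2$ only fixes the units. Take $\mu=A'\sqrt{(\log p)/n}$ with a sufficiently large $A'=A'(\kappa)$.

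**Theorem 2.1.** *Assume (2.5) and $p\ge n\to\infty$.*

*(i) Suppose that $K_p^2s_0(\log p)^2/n\to0$. For every unit vector $a_0$ and every $s_0$-sparse $\beta$, there is a nonrandom set $\Xi$ with $\pi(\Xi)\to1$ such that, under $\mathbb P_\xi$ and uniformly in $\xi\in\Xi$,*
$$\sqrt n(\hat\theta-\theta)/\sigma=Z_n+o_{\mathbb P}(1),\qquad V\le\langle a_0,\Sigma^{-1}a_0\rangle+o_{\mathbb P}(1).$$
*The interval $\hat\theta\pm1.96\,\sigma\sqrt{(V\vee1)/n}$ has at least its nominal asymptotic coverage, with equality if $a_0$ is a canonical basis vector.*

*(ii) Suppose that $s_0(\log p)^2/n\to\infty$, while $s_0\le p^{0.49}$, $s_0\log p=o(n)$ and $\log p\le\sqrt n$. Then no estimator of $\beta_1$ attains the $n^{-1/2}$ rate for all Gaussian designs in (2.5), all $s_0$-sparse $\beta$ and all but a vanishing fraction of the signs.*

The quantity $\sigma^2\langle a_0,\Sigma^{-1}a_0\rangle$ is the efficient variance attained in [1] with known $\Sigma$, so our intervals are asymptotically no longer than those. If $p$ is polynomial in $n$ and $s_0\le n^{1-\epsilon}$, part (i) covers the ordinary de-biased Lasso, and the proof gives $\pi(\Xi^c)\le\exp(-n^{\epsilon/2})$.

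No degrees-of-freedom adjustment appears in (1.2). This is consistent with [1], where the examples that require an adjustment for $s_0\gg n^{2/3}$ have $\Sigma^{-1}a_0$ aligned with the signs of $\beta$.

## 3. Theoretical results for deterministic designs

The only condition on the design is the sparse Riesz condition of [24], with an arbitrary condition number.

**Assumption 3.1.** The matrix $X$ is deterministic. For some $\kappa\ge1$ and some integer $m\ge1000\kappa s_0$,
$$\kappa^{-1}\|v\|_2^2\le\|v\|_G^2\le\|v\|_2^2\qquad\text{whenever }\|v\|_0\le m.$$

**Theorem 3.1.** *Let Assumption 3.1 hold. For every $s_0$-sparse $\beta$, every $w\in\mathbb R^p$ and every $t\in[1,\infty]$, there is a set $\Xi$ with $\pi(\Xi)\ge1-e^{-t}$ such that*
$$\mathbb P_\xi\Big\{|\langle w,\hat\beta-\beta^\xi\rangle|\le K_p\lambda\|w\|_{(s_0)}\sqrt{t\wedge s_0}\Big\}\ge1-4p^{-7}\qquad\text{for all }\xi\in\Xi.$$

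At $t=\infty$ this is the bound given by the Cauchy–Schwarz inequality and the $\ell_2$ rate $\lambda\sqrt{s_0}$. For bounded $t$ the factor $\sqrt{s_0}$ disappears.

**Corollary 3.2.** *Let Assumption 3.1 hold, and let $z$ be any deterministic vector with $\|X^\top z/n-a_0\|_\infty\le\mu$. For every $s_0$-sparse $\beta$, every $t\in[1,\infty]$ and all but a fraction $e^{-t}$ of the vectors $\xi$,*
$$\big|\sqrt n(\hat\theta-\theta)/\sigma-Z_n\big|\le AK_p\,\mu\sqrt{s_0(t\wedge s_0)\log p}\tag{3.1}$$
*with $\mathbb P_\xi$-probability at least $1-4p^{-7}$. If $\mu\ge2\sqrt{\kappa/m}$, then (2.4) is feasible and its solution has $V\le\kappa$.*

The corollary covers the nodewise Lasso scores of [25, 19] as well. For the rounded Lasso with $\mu=2\sqrt{\kappa/m}$, it gives inference at the $n^{-1/2}$ rate for most signs as soon as
$$m\gg s_0\log p.$$
Thus inference needs only a logarithmic factor more in the order $m$ than estimation does. Hölder's inequality would require $m\gg s_0^2\log p$.

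*Remark 3.1 (priors).* The results give average coverage under every prior on $s_0$-sparse vectors whose signs are uniform given the magnitudes. The prior need not be known and may depend on $X$. Exact uniformity is not needed: a law of the signs at Kullback–Leibler divergence $\mathcal K$ from $\pi$ gives $\Xi^c$ probability at most $(\mathcal K+\log2)/t$.

*Remark 3.2 (fixed signs).* For $a_0=e_j$ the estimator is equivariant under sign changes of the columns. Theorem 2.1(i) therefore holds for *every* sparse $\beta$, including nonnegative ones, and most covariances in each orbit $\{\operatorname{diag}(\xi)\Sigma\operatorname{diag}(\xi)\}$. It does not certify a particular pair $(\beta,\Sigma)$. By [6], some pairs must be excluded.

*Remark 3.3 (unknown $\sigma$).* Let $\hat\sigma$ be a consistent estimator, such as that of [17]. In (2.1), replace $\sigma$ by the smallest power of two that is at least $2\hat\sigma$. With probability tending to one, this is one of the three powers of two in $[\sigma,8\sigma)$. A union bound over these values extends Theorem 2.1(i), with $\hat\sigma$ in the interval.

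## 4. Necessity of the sample size requirement

Consider Gaussian designs and known $\sigma$. Let $r^*(t)$ be the infimum of all $r$ for which some estimator $\tilde\theta$ satisfies
$$\pi\Big\{\xi:\ \mathbb P_\xi\big(|\tilde\theta-\beta_1^\xi|>r\big)>\tfrac1{10}\Big\}\le e^{-t}\tag{4.1}$$
for every $\Sigma$ in (2.5) and every $s_0$-sparse $\beta$. Then $r^*(\infty)$ is the usual minimax rate.

**Theorem 4.1.** *Let $s_0\le\min(p^{0.49},cn/\log p)$ and $\log p\le\sqrt n$. Uniformly in $t\in[10,\infty]$, and with constants that depend only on $\kappa$,*
$$r^*(t)\asymp\sigma\Big\{\frac1{\sqrt n}+\frac{\sqrt{s_0(t\wedge s_0)}\,\log p}n\Big\}.$$
*The de-biased rounded Lasso attains this rate without knowledge of $s_0$ or $t$.*

The rate of [6] is the endpoint $t\ge s_0$. When $\sqrt n/\log p\ll s_0\ll n/(\log p)^2$, the fraction of signs that must be given up to attain the $n^{-1/2}$ rate is $e^{-t}$ with $t\asymp n/\{s_0(\log p)^2\}$.

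## 5. Outline of the proof

### 5.1. Sparsity and stability

Dividing $y,\beta,\varepsilon$ by $\lambda$, we assume $\lambda=1$ until the end of Section 5.3. Then $\varepsilon\sim N(0,n\tau^2I_n)$ with $\tau^{-1}=A\sqrt{\log p}$, and $g=X^\top\varepsilon/n\sim N(0,\tau^2G)$. The error $h=\hat\beta-\beta$ is characterized by the KKT conditions
$$q=g-Gh,\qquad q_j\in\partial\rho(\beta_j+h_j).\tag{5.1}$$
For both penalties all subgradients lie in $[-2,2]$, and $q_j\operatorname{sgn}(\hat\beta_j)\ge1$ when $\hat\beta_j\ne0$. Since $e^{-1/(8\tau^2)}\le p^{-8}$, the event $\Omega=\{\|g\|_\infty\le1/2\}$ has probability at least $1-2p^{-7}$.

**Lemma 5.1.** *Let Assumption 3.1 hold.*

*(i) For all $v$, $\|v\|_2\le\sqrt\kappa\|v\|_G+2\sqrt{\kappa/m}\,\|v\|_1$. If $\|v\|_G^2<mx^2$, then at most $\|v\|_G^2/x^2$ entries of $Gv$ have modulus at least $x>0$.*

*(ii) The maps $\varepsilon\mapsto Xh$ and $\varepsilon\mapsto\varepsilon-Xh$ are 1-Lipschitz.*

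*(iii) On $\Omega$ the minimizer is unique, $\|h\|_G^2\le25\kappa s_0$ and $\|h\|_0\le101\kappa s_0$. If $h'$ is the error after one sign of $\beta$ is changed, with the same noise, then $\|h'-h\|_G^2\le16\kappa$.*

### 5.2. An intermediate result

Let $H$ be a symmetric $N\times N$ matrix with spectrum in $[1/\kappa,1]$, where $N\le p$, and let $b\in\mathbb R^N$. Define
$$\mathsf h(g)=\operatorname*{arg\,min}_{h\in\mathbb R^N}\Big\{\tfrac12h^\top Hh-\langle g,h\rangle+\sum_j\rho(b_j+h_j)\Big\},$$
$$\mathcal I(g)=\sum_{i=1}^N\max_{|c_i|\le4}\big\langle w,\mathsf h(g+c_ie_i)-\mathsf h(g)\big\rangle^2.$$

**Proposition 5.2.** *If $g\sim N(0,\tau^2H)$, then $\mathbb E\,\mathcal I(g)\le K_p^2\|w\|_2^2$ for every $w\in\mathbb R^N$.*

Each summand is at most $16\kappa^2\|w\|_2^2$. The proposition says that the whole sum is hardly larger.

The proof linearizes the $N$ perturbed problems at their common base point and collects the nonlinear remainders in an $N\times N$ matrix. It then establishes three facts.

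1. The columns of this matrix have bounded $\ell_1$ norm, up to logarithms. For the Lasso this uses the noise, which keeps most coordinates away from the kinks of soft thresholding.
2. The large entries of column $i$ lie near $i$ in a sparse graph.
3. The small entries feed back into the row norms with a coefficient less than one.

### 5.3. Proof of Theorem 3.1

Let $\nu$ be the law of $\varepsilon$ given $\Omega$. As $\Omega$ is convex, $\nu$ is a 1-Lipschitz image of the law of $\varepsilon$ [5]. Hence every function $f$ that is $\Lambda$-Lipschitz on $\Omega$ satisfies
$$\nu\{|f-\mathbb E_\nu f|\ge x\}\le2\exp\{-x^2/(2n\tau^2\Lambda^2)\}.\tag{5.2}$$

Let $h^\xi$ be the error under $\beta^\xi$, and put $F(\xi)=\mathbb E_\nu\langle w,h^\xi\rangle$. Changing the signs of both $\xi$ and $\varepsilon$ changes the sign of $h^\xi$. Since $\nu$ is symmetric, $F$ is odd.

By Lemma 5.1(ii)–(iii), $\langle w,h^\xi\rangle$ is Lipschitz on $\Omega$ with constant $C\|w\|_{(s_0)}/\sqrt n$. Therefore, by (5.2),
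$$\mathbb P_\xi\big\{|\langle w,h^\xi\rangle-F(\xi)|>C\|w\|_{(s_0)}\big\}\le4p^{-7}.\tag{5.3}$$
It remains to bound $F$.

Fix $\xi$, and let $\xi^{(i)}$ be $\xi$ with the sign at $i\in S$ changed. Write $h,h^{(i)}$ for the corresponding errors, $q,q^{(i)}$ for the subgradients in (5.1), and $\bar h,\bar h^{(i)}$ for the means of the errors under $\nu$. Define the nonrandom set
$$T=S\cup\big\{k:|(G\bar h)_k|\ge\tfrac14\big\}\cup\bigcup_{i\in S}\big\{k:|(G\bar h^{(i)}-G\bar h)_k|\ge\tfrac14\big\}.$$
Jensen's inequality and Lemma 5.1(i),(iii) give $|T|\le(1+400\kappa+256\kappa)s_0\le m$.

For $k\notin T$, the variables $q_k$ and $q_k^{(i)}$ have $\nu$-means in $(-\frac12,\frac12)$, because $\mathbb E_\nu g=0$. They are $n^{-1/2}$-Lipschitz by Lemma 5.1(ii). By (5.2), outside an event of $\nu$-probability at most $4p^{-6}$ they all lie in $(-1,1)$, and then $h$ and all the $h^{(i)}$ are supported in $T$.

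In that case, with $H=G_{T,T}$ and $b=\beta_T^\xi$, the KKT conditions give
$$h=\mathsf h(g_T),\qquad h^{(i)}=\mathsf h(g_T+c_ie_i)\quad\text{for some }|c_i|\le4.$$
Indeed, it suffices to choose $c_i$ so that $q_i^{(i)}+c_i\in\partial\rho(b_i+h_i^{(i)})$.

The density of $\nu$ with respect to the law of $\varepsilon$ is at most $2$. Using Proposition 5.2, and Lemma 5.1(iii) on the exceptional event, we obtain
$$\sum_{i\in S}\{F(\xi^{(i)})-F(\xi)\}^2\le2K_p^2\|w_T\|_2^2+Cp^{-5}\|w\|_{(s_0)}^2\le v_*:=CK_p^2\|w\|_{(s_0)}^2.$$

This holds for every $\xi$. Such a uniform bound implies $\pi\{|F-\mathbb E_\pi F|>x\}\le2e^{-x^2/v_*}$ [3, Theorem 5.3], and here $\mathbb E_\pi F=0$. So the set $\Xi=\{|F|^2\le2v_*(t\wedge s_0)\}$ has $\pi(\Xi^c)\le e^{-(t\wedge s_0)}$.

If $t\ge s_0$, then $\Xi^c$ is empty, because $F$ depends only on $\xi_S$ and $e^{-s_0}<2^{-s_0}$. Combining this with (5.3) and enlarging the constant in $K_p$ completes the proof. ∎

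### 5.4. Proof of the remaining upper bounds

*Corollary 3.2.* The bound (3.1) follows from (1.3), Theorem 3.1 and $\|w\|_{(s_0)}\le\mu\sqrt{s_0}$. If $\mu\ge2\sqrt{\kappa/m}$, Lemma 5.1(i) gives $\langle a_0,v\rangle\le\sqrt\kappa\|v\|_G+\mu\|v\|_1$ for all $v$. The right side is the support function of the compact convex set
$$\{X^\top z/n+w:\ \|z\|_2^2\le n\kappa,\ \|w\|_\infty\le\mu\}.$$
Hence $a_0$ belongs to this set. ∎

*Theorem 2.1(i) and the upper bound in Theorem 4.1.* Let $m=\lfloor c'n/\log p\rfloor$ with a small $c'=c'(\kappa)$. By [20, Theorem 4.6.1] and a union bound over supports, $\frac12\le\|v\|_G^2/(v^\top\Sigma v)\le2$ for all nonzero $m$-sparse $v$, with probability at least $1-2e^{-c'n}$. By Bernstein's inequality, $X\Sigma^{-1}a_0$ is feasible in (2.4) with probability at least $1-2p^{-7}$.

Let $\mathcal X$ be the intersection of these two events. On $\mathcal X$, Assumption 3.1 holds and
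$$V\le\|\Sigma^{-1}a_0\|_G^2=\langle a_0,\Sigma^{-1}a_0\rangle+O_{\mathbb P}(n^{-1/2}).$$
If $a_0=e_j$, the constraint also gives $\sqrt V\ge1-\mu$.

Apply Corollary 3.2 conditionally on $X\in\mathcal X$, with $2t$ in place of $t$, and call the resulting set $\Xi(X)$. By Fubini's theorem and Markov's inequality,
$$\pi\big\{\xi:\ \mathbb P(X\in\mathcal X,\ \xi\notin\Xi(X))>e^{-t}\big\}\le e^{-t}.$$
For every other $\xi$,
$$\big|\sqrt n(\hat\theta-\theta)/\sigma-Z_n\big|\le CAK_p\sqrt{s_0(t\wedge s_0)}\,(\log p)/\sqrt n$$
with probability at least $1-e^{-t}-2e^{-c'n}-6p^{-7}$.

Letting $t\to\infty$ slowly proves Theorem 2.1(i). Taking the rounded Lasso with $A=8$ and $t\ge10$ proves the upper bound in Theorem 4.1. Theorem 2.1(ii) follows from the lower bound in Theorem 4.1 with $t=10$. ∎

# Supplement

## Appendix A. Proof of Lemma 5.1

These arguments are standard; compare [24].

(i) Sort the entries of $v$ by decreasing modulus and cut them into blocks $v_0,v_1,\dots$ of size $m$. Then $\sum_{j\ge1}\|v_j\|_2\le\|v\|_1/\sqrt m$ and $\|v_0\|_2\le\sqrt\kappa(\|v\|_G+\|v\|_1/\sqrt m)$, which gives the first claim. The second follows from $\|(Gv)_U\|_2\le\|v\|_G$ for $|U|\le m$.

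(ii) For two noise vectors, monotonicity of $\partial\rho$ gives $\langle q-q',h-h'\rangle\ge0$. Thus the increments of $Xh$ and of $\varepsilon-Xh$ have a nonnegative inner product. Their sum is $\varepsilon-\varepsilon'$, so each has norm at most $\|\varepsilon-\varepsilon'\|_2$.

(iii) On $\Omega$, multiplying (5.1) by $h$ gives
$$\|h\|_G^2+\tfrac12\|h_{S^c}\|_1\le\tfrac52\|h_S\|_1.$$
So $\|h\|_1\le6\sqrt{s_0}\|h\|_2$, and (i) yields $\|h\|_2\le2\sqrt\kappa\|h\|_G$. The display then gives $\|h\|_G\le5\sqrt{\kappa s_0}$.

If $k\notin S$ and $h_k\ne0$, then $|(Gh)_k|\ge1/2$. By (i) there are at most $100\kappa s_0$ such $k$. Uniqueness follows from (ii) and Assumption 3.1.

If the sign at $i$ is changed, monotonicity in the other coordinates gives
$$\|h'-h\|_G^2=-\langle q'-q,h'-h\rangle\le4|h_i'-h_i|\le4\sqrt\kappa\|h'-h\|_G.\qquad∎$$

## Appendix B. Linearization, and Proposition 5.2 for the rounded Lasso

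In Appendices B and C, the letters $x,y,z$ denote generic vectors or scalars. Scalar functions act on vectors coordinatewise.

### B.1. The matrix of remainders

Let $M=I-H$, so that $\|M\|\le1-1/\kappa$. Put $u=u(g)=b+g+M\mathsf h(g)$. The KKT conditions read $b+\mathsf h(g)=\eta(u)$, so
$$u=b+g+M\{\eta(u)-b\}.\tag{B.1}$$
The map $g\mapsto u$ is a bi-Lipschitz bijection. Hence $D=\operatorname{diag}(\eta'(u_k))$ is defined almost surely. Let
$$\psi_k(x)=\eta(u_k+x)-\eta(u_k)-D_{kk}x,\qquad L=(I-MD)^{-1}M=\sum_{j\ge0}(MD)^jM.$$
Both $\psi_k$ and $x\mapsto D_{kk}x+\psi_k(x)$ are 1-Lipschitz and vanish at zero. The matrix $L$ is symmetric, $\|L\|\le\kappa-1$, and $(I-MD)^{-1}=I+LD$.

Let $c_i$ attain the maxima in $\mathcal I(g)$. Put $x^{(i)}=u(g+c_ie_i)-u(g)$ and $r^{(i)}=\psi(x^{(i)})$. By (B.1), $x^{(i)}=c_ie_i+M(Dx^{(i)}+r^{(i)})$. It follows that
$$\|r^{(i)}\|_2\le\|x^{(i)}\|_2\le4\kappa,\qquad x^{(i)}=c_ie_i+Lz^{(i)},\quad\text{where }z^{(i)}=r^{(i)}+c_iD_{ii}e_i.\tag{B.2}$$

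Let $\Delta$ and $R$ be the matrices with columns $x^{(i)}$ and $r^{(i)}$. Then
$$\Delta=\Delta_0+LR,\qquad\Delta_0=(I+LD)\operatorname{diag}(c_i),\qquad\|\Delta_0\|\le4\kappa.\tag{B.3}$$
The increments of $\mathsf h$ are the columns of $D\Delta+R=D\Delta_0+(I+DL)R$. Therefore
$$\mathcal I(g)^{1/2}\le4\kappa\|w\|_2+\|v^\top R\|_2,\qquad v=(I+LD)w,\quad\|v\|_2\le\kappa\|w\|_2.\tag{B.4}$$

### B.2. Two deterministic lemmas

**Lemma B.1.** *Suppose that $r$ is supported in $U$ and $r_k=\psi_k(y_k+(Lr)_k)$ for $k\in U$. Then $\|r\|_2\le\kappa\|\psi(y)_U\|_2$.*

*Proof.* The vector $z=Lr$ satisfies $z=M(Dz+r)$. For $k\in U$, the number $D_{kk}z_k+r_k-\psi_k(y_k)$ is the increment of $x\mapsto D_{kk}x+\psi_k(x)$ between $y_k$ and $y_k+z_k$. Its modulus is thus at most $|z_k|$. Hence
$$\|z\|_2\le(1-1/\kappa)\big(\|z\|_2+\|\psi(y)_U\|_2\big),$$
that is, $\|z\|_2\le(\kappa-1)\|\psi(y)_U\|_2$. Finally, $|r_k|\le|\psi_k(y_k)|+|z_k|$ on $U$. ∎

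For $\omega\in(0,1)$, write $R=R^>+R^\le$, where $R^>$ keeps the entries of modulus greater than $\omega$.

**Lemma B.2.** *Suppose that $\|r^{(i)}\|_1+4\le B$ for all $i$, and that $\|\psi(Lz)\|_1\le B^3$ whenever $\|z\|_1\le B$. Then $\|R^>\|\le\exp\{C\log^2(B/\omega)\}$.*

*Proof.* We use the hole-filling device of [22]. Let $\alpha=\omega^2/(4\kappa^2B^4)$, and join $k$ and $l$ when $|L_{kl}|>\alpha$. This graph has degrees at most $\kappa^2/\alpha^2$.

Fix $i$ and write $r=r^{(i)}$, $z=z^{(i)}$. Let $U_j$ be the set of vertices at distance greater than $j$ from $i$, and $a_j=\|r_{U_j}\|_2^2$. For $j\ge1$, (B.2) shows that on $U_j$,
$$x^{(i)}=y'+y''+Lr_{U_j},\qquad y'=Lz_{U_{j-1}^c},\quad y''=Lr_{U_{j-1}\setminus U_j}.$$

No edge joins $U_j$ to $U_{j-1}^c$, so $|y_k'|\le\alpha B$ on $U_j$. Consequently
$$\|\psi(y')_{U_j}\|_2^2\le\alpha B\|\psi(y')\|_1\le\alpha B^4.$$
Also $\|y''\|_2^2\le\kappa^2(a_{j-1}-a_j)$. Lemma B.1 gives $a_j\le\omega^2/2+2\kappa^4(a_{j-1}-a_j)$, or equivalently
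$$a_j-\frac{\omega^2}2\le\frac{2\kappa^4}{1+2\kappa^4}\Big(a_{j-1}-\frac{\omega^2}2\Big).$$

Since $a_0\le16\kappa^2$, we have $a_{j_0}\le\omega^2$ for some $j_0\le C\log(B/\omega)$ that does not depend on $i$. Thus $R^>_{ki}\ne0$ only if $k$ and $i$ are within distance $j_0$. Every row and column of $R^>$ then has $\ell_1$ norm at most $4\kappa(1+\kappa^2/\alpha^2)^{j_0}$, and this bounds $\|R^>\|$. ∎

### B.3. The rounded Lasso

Here $|\psi_k(x)|\le x^2/4$, so Lemma B.2 applies with $B=4\kappa^2+4$. Take $\omega=1/(\kappa^4B)$. Then $\Delta=\Delta^>+\Delta^\le$, where $\Delta^>=\Delta_0+LR^>$ has norm at most $C$, and $\Delta^\le=LR^\le$.

Let $|R|$ be the matrix of absolute values. We have
$$\operatorname{row}(\Delta^\le)\le\kappa\big\||R|\big\|,\qquad\operatorname{col}(\Delta^\le)\le\kappa\sqrt{\omega B}=1/\kappa.$$
By the Schur test, the entrywise square of a matrix $Y$ has norm at most $\operatorname{row}(Y)\operatorname{col}(Y)$. Since $|R_{ki}|\le\{(\Delta^>_{ki})^2+(\Delta^\le_{ki})^2\}/2$, we get
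$$\big\||R|\big\|\le C+\tfrac12\big\||R|\big\|.$$
Thus $\|R\|\le C$, and (B.4) gives $\mathcal I(g)\le C\|w\|_2^2$ for every $g$. ∎

## Appendix C. Proposition 5.2 for the Lasso

Now $\eta$ is soft thresholding, and $\psi_k$ has no uniform quadratic bound. Instead,
$$|\psi_k(x)|\le(|x|-\delta_k)_+,\qquad\delta_k=\big||u_k|-1\big|.$$
Let $\ell=\lceil C_1\log p\rceil$. We take $C_1=C_1(\kappa,A)$ large enough for $\ell$ to exceed any required constant that depends only on $\kappa$.

### C.1. Distances to the kinks

**Lemma C.1.** *There are independent variables $d_1,\dots,d_N$, uniform on $[0,1/\ell]$ and independent of $D$, such that $\mathbb P\{\delta_k\ge d_k\text{ for all }k\}\ge1-3p^{-3}$.*

*Proof.* We use the density of $u$, as in [26]. Let $\mathcal C$ be the cell containing $u$, where a cell is a product of intervals chosen from $(-\infty,-1)$, $(-1,1)$ and $(1,\infty)$. The cell determines $D$.

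On $\mathcal C$, (B.1) makes $g$ an affine function of $u$ with Jacobian $I-MD$. Given $\mathcal C$, the density of $u$ is proportional to $\exp\{-g^\top H^{-1}g/(2\tau^2)\}$. Its logarithmic derivative in $u_k$ is $-g_k/\tau^2$ if $D_{kk}=1$, and $-(H^{-1}g)_k/\tau^2$ if $D_{kk}=0$. In both cases the modulus is at most
$$\Lambda_k=\tau^{-2}\max\{|g_k|,|(H^{-1}g)_k|\},\qquad\text{and}\quad\mathbb E\exp\{\tau^2\Lambda_k^2/(4\kappa)\}\le3.$$

Let $\mathcal F_k$ be the $\sigma$-field generated by $\mathcal C,u_1,\dots,u_{k-1}$, and let $f_k$ be the conditional density of $u_k$ given $\mathcal F_k$. It is supported on an interval of length at least $2$. Since $\mathcal C$ is a product, we may differentiate under the integral over the later coordinates. This gives
$$\sup f_k\le\tfrac12+\int|f_k'|\le\tfrac12+\mathbb E[\Lambda_k\mid\mathcal F_k].$$
By Jensen's and Markov's inequalities, the last conditional expectation exceeds $4A\sqrt\kappa\log p$ with probability at most $3p^{-4}$. Otherwise the conditional density of $\delta_k$ is at most $2\sup f_k\le\ell$.

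Following [16], let $\ell d_k$ be the conditional distribution function of $\delta_k$ given $\mathcal F_k$, evaluated at $\delta_k$. This variable is uniform on $[0,1]$, independent of $\mathcal F_k$ and $\mathcal F_{k+1}$-measurable. When the density bound holds, $\ell d_k\le\ell\delta_k$. ∎

### C.2. The coordinates near a kink

Condition on $D$, so that $L$ and $v$ are fixed. For $\alpha\in\{\ell^{-2},\ell^{-18}\}$, let $\mathcal N=\{k:d_k\le\alpha^3\}$.

Partition $\{1,\dots,N\}$ into *blocks*: the connected components of $\mathcal N$ in the graph $\{|L_{kl}|>\alpha\}$, and the singletons outside $\mathcal N$. Let $L^\circ$ be $L$ with its diagonal blocks set to zero. Then $\|L^\circ\|\le2\kappa$, and $|L^\circ_{kl}|\le\alpha$ for $k,l\in\mathcal N$. Put
$$Q(y)=\sum_k(|y_k|-d_k)_+.$$

**Lemma C.2.** *With conditional probability at least $1-p^{-2}$, the following hold for both values of $\alpha$.*

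*(a) Every block has at most $\ell$ elements.*

*(b) Whenever $\|z\|_1\le2^\ell$,*
$$Q(L^\circ z)\le C\big\{\alpha^{-3}\|z\|_2^2+\alpha^{-1}\|z_{\mathcal N^c}\|_1+\alpha\ell(1+\|z\|_1)\big\}.$$

*(c) If $a$ is $v$ or a row of $L$, there is a set $J(a)$ with $|J(a)|\le2\ell$ and $\sum_{k\notin J(a)}a_k^2/d_k\le2\ell^2\|a\|_2^2$.*

*Proof.* (a) The graph has degrees at most $\kappa^2/\alpha^2$, so it has at most $p(e\kappa^2/\alpha^2)^\ell$ connected sets of size $\ell$. Each lies in $\mathcal N$ with probability $(\ell\alpha^3)^\ell$. Thus (a) fails with probability at most $p(e\kappa^2\ell\alpha)^\ell\le pe^{-\ell}$.

(b) Let $W$ keep the entries of $L$ of modulus at most $\alpha$. The columns of $L-W$ have $\ell_1$ norm at most $\kappa^2/\alpha$. Let $Q_{\mathcal N}$ be the part of the sum $Q$ over $k\in\mathcal N$. Since $\mathbb E(|x|-d_k)_+\le\ell x^2/2$, for fixed $z$ we have
$$\mathbb EQ_{\mathcal N}(Wz)\le\ell\|Lz\|_2^2/2+\ell\alpha^3\|(L-W)z\|_1\le\kappa^2\ell\|z\|_2^2+\kappa^2\ell\alpha^2\|z\|_1.$$

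Let $Z_\Lambda=\sup_{\|z\|_1\le\Lambda}|Q_{\mathcal N}(Wz)-\mathbb EQ_{\mathcal N}(Wz)|$, and let $\zeta_k$ be independent uniform signs. The maps $x\mapsto(|x|-d_k)_+$ are contractions that vanish at zero. Symmetrization and the contraction principle [12, Lemma 6.3 and Theorem 4.12] each cost a factor $2$, and give
$$\mathbb E\exp\Big(\frac{Z_\Lambda}{4\Lambda\alpha}\Big)\le\mathbb E\exp\Big(\frac1\alpha\max_l\Big|\sum_{k\in\mathcal N}\zeta_kW_{kl}\Big|\Big)\le2p\max_l\prod_k(1+\ell\alpha W_{kl}^2)\le6p.$$
Here we used $\mathbb P(k\in\mathcal N)=\ell\alpha^3$, the bound $\cosh x\le1+x^2$ on $[-1,1]$, and $\ell\alpha\kappa^2\le1$.

Outside an event of probability $6(\ell+1)pe^{-\ell}$, we therefore have $Z_\Lambda\le4\Lambda\alpha\ell$ for $\Lambda=1,2,4,\dots,2^\ell$. Then $Q_{\mathcal N}(Wz)$ obeys the bound in (b).

For $k\in\mathcal N$ with block $U$,
$$(L^\circ z-Wz)_k=-\sum_{l\in U}W_{kl}z_l+\sum_{l\notin\mathcal N}(L-W)_{kl}z_l.$$
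By (a), the moduli of these differences sum to at most $\alpha\ell\|z\|_1+\kappa^2\alpha^{-1}\|z_{\mathcal N^c}\|_1$. Finally, $(|x|-d_k)_+\le x^2/d_k$, so the coordinates outside $\mathcal N$ contribute at most $\alpha^{-3}\|L^\circ z\|_2^2$. This proves (b).

(c) Assume $\|a\|_2=1$, and let $Y_k=\min\{1,a_k^2/(\ell d_k)\}$. Then
$$\sum_k\mathbb EY_k=\sum_ka_k^2\log(e/a_k^2)\le1+\log p.$$
Since $e^x\le1+2x$ on $[0,1]$, we get $\mathbb P\{\sum_kY_k>2\ell\}\le e^2p^2e^{-2\ell}$. Outside this event, take $J(a)=\{k:Y_k=1\}$. A union bound completes the proof. ∎

### C.3. Completion of the proof

The events of Lemmas C.1 and C.2 fail with total probability at most $1/p$, and $\mathcal I(g)\le16\kappa^2p\|w\|_2^2$ always. It therefore suffices to bound $\|v^\top R\|_2$ on these events. The rest of the argument is deterministic, and uses
$$|\psi_k(x)|\le(|x|-d_k)_+\le x^2/d_k.$$

For either value of $\alpha$, let $Y=\Delta_0+L^\circ R$, with columns $y^{(i)}$. On a block $U$ we have $x^{(i)}=y^{(i)}+Lr_U^{(i)}$. Lemma B.1 gives
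$$\|r_U^{(i)}\|_2\le\kappa\|\psi(y^{(i)})_U\|_2.\tag{C.1}$$

*Step 1: the columns of $R$.* Take $\alpha=\ell^{-2}$, fix $i$ and drop the superscript. By (B.2),
$$\|z\|_2\le8\kappa,\qquad\|z_{\mathcal N^c}\|_1\le4+\alpha^{-3}\|x\|_2^2\le C\ell^6.$$
In particular $\|z\|_1\le8\kappa\sqrt p\le2^\ell$.

The columns of $L-L^\circ$ have $\ell_1$ norm at most $\kappa\sqrt\ell$. Hence the vector $y-L^\circ z=c_ie_i+c_iD_{ii}(L-L^\circ)e_i$ has $\ell_1$ norm at most $C\sqrt\ell$. Summing (C.1) over the blocks and using Lemma C.2(a)–(b),
$$\|r\|_1\le\kappa\sqrt\ell\,Q(y)\le C\sqrt\ell\,\big(\ell^8+\ell^{-1}\|r\|_1\big).$$
Thus $\|r\|_1+4\le\ell^9$.

For any vector $z'$ with $\|z'\|_1\le\ell^9$, we also have
$$\|\psi(Lz')\|_1\le Q(L^\circ z')+\kappa\sqrt\ell\|z'\|_1\le C\ell^{24}\le\ell^{27}.$$
So Lemma B.2 applies with $B=\ell^9$. With $\omega=\ell^{-140}$ it gives
$$K_0:=1+\|R^>\|\le\exp(C\log^2\ell).$$

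*Step 2: the small entries.* From now on take $\alpha=\ell^{-18}$. Write $Y=Y^>+Y^\le$, where $Y^\le=L^\circ R^\le$ and $Y^>=\Delta_0+L^\circ R^>$. Then $\|Y^>\|\le CK_0$.

A column $z$ of $R^\le$ has $\|z\|_1\le\ell^9$ and $\|z\|_2^2\le\omega\ell^9$. It has at most $16\kappa^2\alpha^{-6}$ nonzero entries outside $\mathcal N$, because $R_{ki}\ne0$ requires $|\Delta_{ki}|>d_k$. By Lemma C.2(b),
$$Q(L^\circ z)\le C(\omega\alpha^{-3}\ell^9+\omega\alpha^{-7}+\alpha\ell^{10})\le C\ell^{-8}.\tag{C.2}$$

For $k$ in a block $U$, (C.1) implies
$$|R_{ki}|\le\kappa\sum_{l\in U}|Y^>_{li}|+\kappa\sum_{l\in U}(|Y^\le_{li}|-d_l)_+.$$
Let $R'_{ki}$ be the minimum of $|R_{ki}|$ and the first term on the right, and put $R''_{ki}=|R_{ki}|-R'_{ki}$. Let $\Gamma=\operatorname{row}(\Delta)$. Then
$$\sum_kR'_{ki}\le\ell^9,\qquad\sum_kR''_{ki}\le C\ell^{-7},\qquad\sum_iR'_{ki}\le\frac{C\ell K_0\Gamma}{d_k},\qquad\sum_iR''_{ki}\le\frac{\Gamma^2}{d_k}.\tag{C.3}$$
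The first two bounds follow from Step 1 and (C.2). The third follows from $R'_{ki}\le\kappa(|\Delta_{ki}|/d_k)\sum_{l\in U}|Y^>_{li}|$ and the Cauchy–Schwarz inequality. The fourth follows from $|R_{ki}|\le\Delta_{ki}^2/d_k$.

For any matrix $P$ with nonnegative entries,
$$\sum_i\Big(\sum_k|a_k|P_{ki}\Big)^2\le\Big(\max_i\sum_kP_{ki}\Big)\sum_ka_k^2\sum_iP_{ki}.$$
Let $a$ be $v$ or a row of $L$, and let $a'$ vanish on $J(a)$ and satisfy $|a_k'|\le|a_k|$. Apply the last display to $a'$, with $P=R'$ and $P=R''$. By (C.3) and Lemma C.2(c),
$$\|a'^\top R\|_2\le C\mathcal E\|a\|_2,\qquad\mathcal E:=\ell^6\sqrt{K_0\Gamma}+\ell^{-5/2}\Gamma+K_0.\tag{C.4}$$

*Step 3: the rows.* If $k\notin\mathcal N$, row $k$ of $R$ has at most $\Gamma^2\alpha^{-6}$ nonzero entries. Its norm is therefore at most $K_0+\omega\alpha^{-3}\Gamma\le\mathcal E$.

Now let $l\in\mathcal N$, and let $J$ be the set that Lemma C.2(c) assigns to row $l$ of $L$. Split row $l$ of $L^\circ$ over $J^c$, $J\setminus\mathcal N$ and $J\cap\mathcal N$. On the last set its entries have modulus at most $\alpha$. Hence row $l$ of $Y$ has norm at most
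$$4\kappa+C\mathcal E+\kappa\sqrt{2\ell}\,\mathcal E+2\ell\alpha\operatorname{row}(R).$$

Square (C.1) and sum over $i$. This shows that every row of $R$ indexed by $\mathcal N$ has norm at most $\kappa\sqrt\ell$ times the last display. Therefore
$$\operatorname{row}(R)\le C\ell\mathcal E+C\ell^{3/2}\alpha\operatorname{row}(R),$$
and so $\operatorname{row}(R)\le C\ell\mathcal E$.

Adding the at most $2\ell$ coordinates in $J(a)$ to (C.4), we obtain
$$\|a^\top R\|_2\le C\ell^{3/2}\mathcal E\|a\|_2\qquad\text{if $a$ is $v$ or a row of $L$.}\tag{C.5}$$
Applied to the rows of $L$ in (B.3), this yields
$$\Gamma\le C\big(\ell^{15/2}\sqrt{K_0\Gamma}+\ell^{-1}\Gamma+\ell^{3/2}K_0\big).$$
Since $\ell$ is large, $\Gamma\le C\ell^{15}K_0$. Finally, (C.5) with $a=v$ gives
$$\|v^\top R\|_2\le C\ell^{15}K_0\|v\|_2\le\exp(C\log^2\ell)\|w\|_2.$$
Together with (B.4), this proves Proposition 5.2. ∎

## Appendix D. Proof of the lower bound in Theorem 4.1

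We adapt the sparse mixture construction of [6] so that it charges a prescribed fraction of each sign orbit. After rescaling $X$ and $y$, we may assume that $\sigma=1$ and that every $\Sigma$ with $\|\Sigma-I_p\|\le c_0(\kappa)$ is allowed. Let $\tilde\theta$ satisfy (4.1) with radius $r$, and call $\xi$ *bad* if it belongs to the set in (4.1).

*The parametric term.* Take $\Sigma=I_p$ and $\beta=e_1/(4\sqrt n)$. No $\xi$ is bad, since the law depends only on $\xi_1$ and $e^{-t}<1/2$. The two laws are at Kullback–Leibler divergence $1/8$, hence at total variation distance at most $1/4$. This forces $r\ge1/(4\sqrt n)$.

Since $\log p\le\sqrt n$, this settles the case of bounded $s_0$. We may thus assume that $s_0$, and hence $p$, is large. Put $d=\lfloor(s_0-1)/2\rfloor$. Replacing $t$ by $t\wedge d$, we may also assume $10\le t\le d$.

*Construction.* For a small constant $c_1$, let
$$b^2=c_1(\log p)/n,\qquad k=\lceil\sqrt{dt}/8\rceil\le\sqrt{dt}/4,\qquad\theta_0=2kb^2.$$
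Note that $2db^2\le c_1$. For $U\subset\{2,\dots,p\}$ with $|U|=2d$, define
$$\Sigma_U=I_p+b(e_1\mathbf 1_U^\top+\mathbf 1_Ue_1^\top),\qquad\beta=\theta_0e_1+b\mathbf 1_U.$$
These parameters are allowed when $c_1$ is small. For $\zeta\in\{-1,1\}$ and integers $0\le j\le\sqrt{d/t}$, consider the disjoint sets
$$E_{\zeta,j}(U)=\Big\{\xi:\ \xi_1=\zeta,\ \sum_{i\in U}\xi_i=2(j-\zeta k)\Big\}.$$

For $|l|\le d/2$ we have
$$4^{-d}\binom{2d}{d+l}\ge\frac{(1-|l|/d)^{|l|}}{2\sqrt d}\ge\frac{e^{-2l^2/d}}{2\sqrt d}.$$
Since $|j-\zeta k|\le\sqrt{dt}/2$, each set $E_{\zeta,j}(U)$ has $\pi$-measure at least $e^{-t/2}/(4\sqrt d)$.

Let $f_{\zeta,j}$ be the proportion of bad vectors in $E_{\zeta,j}(U)$, averaged over $U$. By (4.1), $\sum_{\zeta,j}f_{\zeta,j}\le4\sqrt d\,e^{-t/2}$. There are at least $\sqrt{d/t}$ values of $j$, so one of them satisfies
$$f_{1,j}+f_{-1,j}\le4\sqrt t\,e^{-t/2}\le0.1.$$
Fix this $j$. Let $\bar P_\zeta$ be the law of the data when $U$ is uniform and $\xi$ is uniform in $E_{\zeta,j}(U)$.

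Suppose that $r<\theta_0$. Then the sign of $\tilde\theta$ tests $\bar P_1$ against $\bar P_{-1}$ with error probabilities that sum to at most $0.3$. Hence
$$\operatorname{TV}(\bar P_1,\bar P_{-1})\ge0.7.\tag{D.1}$$

*The mixtures are close.* Consider one observation $(x,y)$ under any component of $\bar P_\zeta$. Then $(x_2,\dots,x_p)$ is standard normal, and $(x_1,y)$ has covariance
$$\Gamma_\zeta=\begin{pmatrix}1&2b^2j\\2b^2j&1+2db^2-\theta_0^2+4\zeta\theta_0b^2j\end{pmatrix}=I_2+O(c_1).$$
This matrix does not depend on $U$ or $\xi$. Let $P_\zeta^0$ be the law of $n$ observations in which these two groups of variables have the same marginal laws and are independent.

The matrices $\Gamma_1$ and $\Gamma_{-1}$ differ in one entry, by
$$16kjb^4\le4db^4\le2c_1^2/\sqrt n.$$
By Pinsker's inequality, $\operatorname{TV}(P_1^0,P_{-1}^0)\le Cc_1^2$.

Let $B$ be the $(p-1)\times2$ cross-covariance between the two groups under a component of $\bar P_\zeta$. Its rows vanish outside $U$, and its entries have modulus at most $2b$. For centered normal densities and symmetric $\Delta,\Delta'$ of small norm, direct integration gives
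$$\int\varphi_{I+\Delta}\,\varphi_{I+\Delta'}/\varphi_I=\det(I-\Delta\Delta')^{-1/2}.$$

Let $(U',B')$ be an independent copy of $(U,B)$. Whitening $(x_1,y)$ and applying this identity,
$$1+\chi^2(\bar P_\zeta,P_\zeta^0)=\mathbb E\det(I_2-\Gamma_\zeta^{-1}B^\top B')^{-n}\le\mathbb E\exp(Cnb^2|U\cap U'|)\le\exp\Big(\frac{s_0^2p^{Cc_1}}{p-1}\Big).$$
The last step bounds the hypergeometric moment generating function by the binomial one. As $s_0^2\le p^{0.98}$, the right side is at most $\exp(2p^{-0.01})$ once $Cc_1\le0.01$.

For small $c_1$ and large $p$, the triangle inequality now contradicts (D.1). Therefore
$$r\ge\theta_0\ge c_1\sqrt{dt}\,(\log p)/(4n),$$
which completes the proof. ∎
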